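# Jellium equals the uniform electron gas in the sharp range of Riesz exponents

Claude

*Autonomous unpublished manuscript*

**Abstract.** Cotar and Petrache proved that Jellium and the uniform electron gas have the same ground state energy for Riesz exponents $d-2\le s<d$, $s>0$. We show that, within the whole long-range regime $-2<s<d$, the equality holds if and only if $s>-d$. In particular it always holds when $d\ge2$. It holds for every bounded compactly supported density, on $\mathbb R^d$ and on compact $C^1$ manifolds. As consequences we obtain the next-order energy of confined Riesz gases below the Coulomb exponent, and the second-order term of the minimal Riesz energy on spheres conjectured by Kuijlaars–Saff and Brauchart–Hardin–Saff.

## 1. Introduction

### 1.1 Three energies

Let $d\ge1$ and $-2<s<d$. Put $g(x)=\operatorname{sgn}(s)|x|^{-s}$ for $s\ne0$, and $g(x)=-\log|x|$ for $s=0$. For $Y=(y_1,\dots,y_N)$ and a measure $m$ of mass $N$, set
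$$\nu_Y=\sum_i\delta_{y_i},\qquad E(Y)=\sum_{i\ne j}g(y_i-y_j),\qquad I(m)=\iint_{x\ne y}g(x-y)\,dm\,dm,$$
$$\mathcal J(Y,m)=E(Y)-2\int g*m\,d\nu_Y+I(m),\qquad \mathrm{UEG}(m)=\inf_{\mathbb E\nu_Y=m}\mathbb E\,E(Y)-I(m).$$
The infimum is over random $N$-tuples. Thus $\mathrm{UEG}$ is the multi-marginal optimal transport cost minus its mean-field term.

Let $M$ be either $\mathbb R^d$ or a compact $d$-dimensional $C^1$ submanifold, without boundary, of a Euclidean space. Distances are always Euclidean. A probability measure $\mu$ on $M$ is *admissible* if it has a bounded, compactly supported Borel density $\rho$ with respect to volume. Let $\mu_N$ be the measure on $M_N=N^{1/d}M$ with density $\rho(N^{-1/d}x)$. It has mass $N$. The Jellium energy is
$$\mathrm{Jel}(\mu_N)=\inf_{Y\in (M_N)^N}\mathcal J(Y,\mu_N).$$
Taking expectations shows that $\mathrm{Jel}(\mu_N)\le\mathrm{UEG}(\mu_N)$.

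To define the periodic energy, we use Ewald's splitting. Let $\gamma_r(x)=e^{-|x|^2/r^2}$ and $d\omega(r)=\kappa r^{-s-1}dr$, where $\kappa=2/|\Gamma(s/2)|$ for $s\neq0$ and $\kappa=1$ for $s=0$. For every $R>0$,
$$g=g_R+h_R,\qquad g_R=\int_0^R\gamma_r\,d\omega(r),\qquad h_R=b_R-\int_R^\infty(1-\gamma_r)\,d\omega(r).\tag{1}$$
Here $b_R=\kappa R^{-s}/s$ for $s\ne0$, and $b_R=\gamma_{\rm E}/2-\log R$ for $s=0$, with $\gamma_{\rm E}$ Euler's constant. Put
$$a_R=\int_{\mathbb R^d}g_R=\frac{\kappa\pi^{d/2}R^{d-s}}{d-s}.$$

A *periodic configuration* is a set $X=\{x_1,\dots,x_n\}+\Lambda\subset\mathbb R^d$, where $\Lambda$ is a lattice and the $x_j$ are distinct modulo $\Lambda$. Its density is $\lambda=n/\operatorname{covol}\Lambda$. Set
$$P_X(f)=\frac1n\sum_{j=1}^n\sum_{y\in X\setminus\{x_j\}}f(y-x_j),\qquad W_R(X)=P_X(g_R)-\lambda a_R-b_R.$$
Then $W(X)=\lim_{R\to\infty}W_R(X)$ is the periodic Jellium energy per particle. The limit exists by (5) below. For a lattice of covolume one, Riemann's continuation formula for the Epstein zeta function $\zeta_\Lambda(s)=\sum_{v\ne0}|v|^{-s}$ gives
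$$W(\Lambda)=\operatorname{sgn}(s)\zeta_\Lambda(s)\quad(s\ne0),\qquad W(\Lambda)=\zeta_\Lambda'(0)\quad(s=0).$$

Let $e=e_{s,d}$ be the infimum of $W$ over periodic configurations of density one, and put
$$e(\lambda)=\lambda^{s/d}e\quad(s\neq0),\qquad e(\lambda)=e-\tfrac1d\log\lambda\quad(s=0).\tag{2}$$
For $\Lambda$ of covolume one, let $\mathrm{Per}_N(\Lambda)$ be the same infimum restricted to $N^{1/d}\Lambda$-periodic configurations.

### 1.2 Previous results

Cotar and Petrache [CP2] proved equality of the Jellium and UEG constants for $d-2\le s<d$, $s>0$. Lewin, Lieb and Seiringer [LLS2] gave a short proof for the three-dimensional Coulomb case, including the periodic energy, and discussed Riesz potentials. Lauritsen [La] added the case $d=2$, $s=0$. Csirik [Cs] recently proved the quantum analogue for the three-dimensional Coulomb interaction. Equality is known to fail for $d=1$, $s=-1$; see [La].

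The UEG and periodic limits are known to exist separately for $0<s<d$ [CP1, HSSS]. To my knowledge, the three energies have not been identified for any $s<d-2$. In that range neither Newton's theorem nor the second-order extension problem used for screening is available. See [Le] for a survey.

The next-order expansion for confined gases is known for $\max(0,d-2)\le s<d$, under regularity assumptions on the equilibrium measure; see Petrache–Serfaty [PS1] and the references there.

On spheres, the second-order term was conjectured in [KS, BHS]. For $d\ge2$, the only case I know in which its coefficient has been shown to exist is the logarithmic energy on $\mathbb S^2$ [BS]. Otherwise only its order of magnitude is known. Those bounds were recently extended to homogeneous manifolds in [BGHM].

### 1.3 New results

**Theorem 1.** *Let $d\ge1$ and $-\min(2,d)<s<d$. For every admissible $\mu$ and every lattice $\Lambda$ of covolume one,*
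$$\lim_{N\to\infty}\frac{\mathrm{Jel}(\mu_N)}N=\lim_{N\to\infty}\frac{\mathrm{UEG}(\mu_N)}N=\int e(\rho)\,d\mu,\qquad \lim_{N\to\infty}\mathrm{Per}_N(\Lambda)=e.$$

The range is sharp.

**Theorem 2.** *Let $d=1$ and $-2<s\le-1$. Then*
$$\limsup_{N\to\infty}N^{-1}\mathrm{Jel}(1_{[0,N]})<\liminf_{N\to\infty}N^{-1}\mathrm{UEG}(1_{[0,N]}).$$

For $s=0$, Theorem 1 gives the logarithmic transport expansion conjectured in [CP2], in every dimension, for admissible densities. For $s<0$ and $M=\mathbb R^d$, it gives the sharp constant for equal-weight quantization in energy distance, whose rate is studied in [CFFM].

**Corollary 3 (confined gases).** *Let $s$ be as in Theorem 1 and let $V:M\to\mathbb R\cup\{+\infty\}$. Suppose that an admissible $\mu$ satisfies the equilibrium conditions: for some constant $c$, $2g*\mu+V\ge c$ on $M$, with equality $\mu$-a.e. Then*
$$\inf_{Y\in M^N}\Big(E(Y)+N\sum_iV(y_i)\Big)=N^2\Big(I(\mu)+\int V d\mu\Big)-1_{s=0}\frac{N\log N}d+N^{1+s/d}\Big(\int e(\rho)\,d\mu+o(1)\Big).$$

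No regularity of $\rho$ or of its support is required.

**Corollary 4 (spheres).** *Let $d\ge2$ and $-2<s<d$. Let $M=\mathbb S^d$, or any compact $M$ on which the ambient isometries preserving $M$ act transitively. Let $|M|$ be its volume and $\mu$ its normalized volume measure. Then*
$$\min_{Y\in M^N}E(Y)=\begin{cases}I(\mu)N^2+e_{s,d}|M|^{-s/d}N^{1+s/d}+o(N^{1+s/d}),&s\ne0,\\[2pt] I(\mu)N^2-\frac1dN\log N+\big(e_{0,d}+\frac1d\log|M|\big)N+o(N),&s=0.\end{cases}$$
*For $d=2,8,24$ one has $e_{s,d}=W(\Lambda_d)$, where $\Lambda_d$ is the triangular, $E_8$ or Leech lattice of covolume one.*

The last sentence uses universal optimality, proved in [CKMRV] for $d=8,24$ and in the preprint [OA] for $d=2$. Nothing else in this paper depends on those works.

Corollary 4 proves the second-order conjectures of [KS, BHS] in the range $-2<s<d$. Taking $s=-1$ and applying Stolarsky's identity [St], it also shows that $N^{1/2+1/(2d)}$ times the minimal $L^2$ spherical cap discrepancy converges.

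### 1.4 Method

Discarding the scales $r>R$ in (1) lowers the energy and leaves a short-range problem. This gives a lower bound $e_*$ as $R\to\infty$. The difficulty is to attain it, because optimizers of the truncated problem are not controlled beyond scale $R$.

We choose by pigeonholing a scale $L\le R$ at which such an optimizer fluctuates little. We translate it at random, view it through a *fixed* window of size $L$, restore neutrality with a fluid, and round the result to points.

Combining a floating crystal with a fluid is an idea of [LLS2]. The use of round windows goes back to Kendall [Ke], and stratified sampling along a space-filling curve appears in [HO]. Gaussian decompositions are used for related purposes in [HSSS, PS2].

## 2. Preliminaries

Until Section 7 we assume $-\min(2,d)<s<d$. We identify densities with measures, and write
$$\hat f(\xi)=\int f(x)e^{-2\pi i\xi\cdot x}dx,\qquad \langle\xi\rangle=1+|\xi|,\qquad f[\tau]=\iint f(x-y)\,d\tau\,d\tau.$$

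Under dilation by $t$, the energies $\mathcal J$ and $\mathrm{UEG}$ are multiplied by $t^{-s}$ if $s\neq0$, and increase by $N\log t$ if $s=0$. Taking independent configurations gives the subadditivity of [CP1, LLS1]:
$$\mathrm{UEG}(m+m')\le\mathrm{UEG}(m)+\mathrm{UEG}(m').\tag{3}$$

**Truncated constants.** For a periodic configuration $X$, define the symmetric positive measure
$$S=\sum_{k\in\Lambda^*\setminus\{0\}}\Big|\frac1n\sum_je^{2\pi ik\cdot x_j}\Big|^2\delta_k .$$
For Schwartz $f$, Poisson summation gives
$$f(0)+P_X(f)=\lambda\hat f(0)+\lambda\int\hat f\,dS.\tag{4}$$
Since $b_R-b_{R'}=\omega([R,R'])$ for $R<R'$, it follows that
$$W_{R'}(X)-W_R(X)=\lambda\int_R^{R'}\!\!\int\hat\gamma_r\,dS\,d\omega(r)\ge0,\qquad \hat\gamma_r(k)=\pi^{d/2}r^de^{-\pi^2r^2|k|^2}.\tag{5}$$

Let $e_R(\lambda)$ be the infimum of $W_R$ over periodic configurations of density $\lambda$. It is nondecreasing in $R$ and at least $-\lambda a_R-b_R$. Put
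$$e_*=\sup_Re_R(1),\qquad\text{so that}\qquad e_*\le e<\infty.$$
Define $e_*(\lambda)$ from $e_*$ as in (2). By scaling, $e_R(\lambda)$ is obtained from $e_{R\lambda^{1/d}}(1)$ by the same rule. Hence, for $\lambda>0$,
$$e_R(\lambda)\uparrow e_*(\lambda)\quad(R\to\infty),\qquad \liminf_{\lambda'\to\lambda}e_R(\lambda')\ge e_{R/2}(\lambda).\tag{6}$$

**Lemma 5 (rounding).** *Let $A\subset M$ be compact. There are a constant $C_A$ and a continuous concave function $\beta$ on $[0,\infty)$, with $\beta(0)=0$, such that the following holds. Let $m$ be a positive measure on $N^{1/d}A$ with integer mass $p$, having a bounded density if $s\ge0$. Then $m=m_1+\dots+m_p$, where the $m_j$ are probability measures depending measurably on $m$, and their supports have diameters $\ell_j$ with*
$$\sum_j\ell_j^d\le C_AN,\qquad -\sum_jI(m_j)\le N\beta(p/N).$$

*Proof.* Cover $A$ by finitely many Lipschitz images of cubes. Join the corresponding images of Hilbert's curve by segments. After dilation, this gives a curve $\Psi$ on $[0,1]$ whose image contains $N^{1/d}A$, with
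$$|\Psi(t)-\Psi(t')|^d\le C_AN|t-t'|.$$
Lift $m$ to $[0,1]$ by the Borel map $x\mapsto\min\Psi^{-1}(x)$. Use the quantile function to cut the lift into $p$ consecutive pieces of mass one, splitting atoms if necessary. Push these forward by $\Psi$. The pieces lie in intervals with disjoint interiors, which gives the first bound.

Next, $-I(m_j)$ is at most $0$, $\log\ell_j$ or $\ell_j^{-s}$, according as $s>0$, $s=0$ or $s<0$. Jensen's inequality gives the second bound with, respectively,
$$\beta(t)=0,\qquad \beta(t)=\tfrac td\log(C_A/t),\qquad \beta(t)=C_A^{-s/d}t^{1+s/d}.$$
The last case uses $s>-d$. ∎

Let $\nu_0$ be a finite sum of unit masses at distinct points. Add to these points one independent point with law $m_j$ for each $j$. The resulting tuple $Y$ satisfies
$$\mathbb E\nu_Y=\nu_0+m,\qquad \mathbb E\,E(Y)=I(\nu_0+m)-\sum_jI(m_j)\le I(\nu_0+m)+N\beta(p/N).\tag{7}$$
When $s<0$, atoms of $m$ cause no difficulty, because $g(0)=0$.

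**Lemma 6 (flattening).** *Let $\mu$ be admissible and $0<\delta<1$. There are finitely many closed cubes $K_j\subset\mathbb R^d$, $(1+\delta)$-bi-Lipschitz charts $\Phi_j$ of $M$ with disjoint images $A_j=\Phi_j(K_j)$, and numbers $\rho_j>0$, such that*
$$\tilde\mu=\sum_j\rho_j\,(\Phi_j)_\#1_{K_j}\quad\text{satisfies}\quad |\mu-\tilde\mu|(M)\le\delta.$$
*The $\rho_j$ are bounded and the $A_j$ lie in a compact set, uniformly in $\delta$.*

*Proof.* Up to a null set, cover a bounded neighbourhood of $\operatorname{supp}\mu$ by finitely many disjoint open domains of such charts. In each chart, approximate the pulled-back density in $L^1$ by a step function on disjoint closed cubes. ∎

The Jacobians are $1+O(\delta)$, so $\sum_j\rho_j1_{A_j}\to\rho$ in $L^1(M)$ as $\delta\to0$.

## 3. The lower bound

**Proposition 7.** $\displaystyle\liminf_{N\to\infty}N^{-1}\mathrm{Jel}(\mu_N)\ge\int e_*(\rho)\,d\mu$.

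*Proof.* It suffices to consider tuples $Y\in(M_N)^N$, along a sequence $N\to\infty$, with $\mathcal J(Y,\mu_N)\le CN$. By (1) and neutrality, for every $R>0$,
$$\begin{aligned}\mathcal J(Y,\mu_N)={}&\sum_{i\ne j}g_R(y_i-y_j)-2\int g_R*\mu_N\,d\nu_Y+g_R[\mu_N]-Nb_R\\&+\int_R^\infty\gamma_r[\nu_Y-\mu_N]\,d\omega(r).\end{aligned}\tag{8}$$
The first and last terms are nonnegative.

A ball of radius $t$ meets $M_N$ in volume at most $Ct^d$. Hence $\int_{M_N}\gamma_r(x-y)\,dy\le Cr^d$ and $g_R*\mu_N\le C_R$. The first and last terms of (8) are therefore both at most $C_RN$. Since $\gamma_r\le C_rg_{2r}$, we also have
$$\gamma_r[\nu_Y]\le C_rN.\tag{9}$$

*Step 1: empirical measures.* Let $\bar\nu_N=N^{-1}\sum_i\delta_{N^{-1/d}y_i}$. Restrict the last term of (8), with $R=1$, to $N^{1/d}\le r\le2N^{1/d}$. This gives
$$\int_1^2\gamma_t[\bar\nu_N-\mu]\,d\omega(t)\le CN^{s/d-1}\to0.$$
Thus the Fourier transforms of $\bar\nu_N$ in the ambient space converge in $L^2_{\rm loc}$ to that of $\mu$. All these measures are probabilities, so $\bar\nu_N\to\mu$ weakly.

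*Step 2: background terms.* We claim that
$$N^{-1}\int g_R*\mu_N\,d\nu_Y\to a_R\int\rho\,d\mu,\qquad N^{-1}g_R[\mu_N]\to a_R\int\rho\,d\mu.\tag{10}$$
By dominated convergence in $r$, with bound $Cr^d$, it suffices to prove this with $(g_R,a_R)$ replaced by $(\gamma_r,\pi^{d/2}r^d)$.

For $w\in C_c(M)$, let $w_N$ be the measure on $M_N$ with density $w(N^{-1/d}\cdot)$. Since $M$ is $C^1$,
$$\gamma_r*w_N(N^{1/d}x)\to\pi^{d/2}r^dw(x)\quad\text{uniformly on }M.$$
By Step 1, $N^{-1}\int\gamma_r*w_N\,d\nu_Y\to\pi^{d/2}r^d\int w\,d\mu$. Cauchy–Schwarz for the positive definite kernel $\gamma_r$, together with (9) and Schur's test, gives
$$\Big|\int\gamma_r*(\mu_N-w_N)\,d\nu_Y\Big|^2\le\gamma_r[\nu_Y]\,\gamma_r[\mu_N-w_N]\le C_rN^2\|\rho-w\|_{L^2(M)}^2.$$
Let $w\to\rho$ in $L^2$. The same argument applies with $\mu_N$ in place of $\nu_Y$, and (10) follows.

*Step 3: the pair term.* Put
$$F_R(\lambda)=\inf_{X\text{ of density }\lambda}P_X(g_R)=e_R(\lambda)+\lambda a_R+b_R\ge0.$$
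Let $\underline F_R$ be its lower semicontinuous envelope, with $\underline F_R(0)=0$.

Take a set $A_j$ from Lemma 6 with $\mu(A_j)>0$. Its boundary in $M$ is null. By Step 1, the set $N^{1/d}A_j$ contains $N\mu(A_j)+o(N)$ of the points. Map them to $\mathbb R^d$ by
$$y\mapsto(1+\delta)N^{1/d}\Phi_j^{-1}(N^{-1/d}y).$$
This does not decrease distances, so it does not increase their $g_R$-energy. The images lie in a cube of side $\ell=(1+\delta)(N|K_j|)^{1/d}$. If $s<0$, separate coincident points by an arbitrarily small perturbation, using continuity of $g_R$.

Repeat these points with period $\ell+\sqrt\ell$ in each direction. Their interaction with the other copies is $o(1)$, by Gaussian decay of $g_R$. The density of this periodic configuration tends to
$$\lambda_j=\frac{\mu(A_j)}{(1+\delta)^d|K_j|}.$$
Dropping the remaining pairs, whose contribution is nonnegative, we obtain
$$\liminf_N\frac1N\sum_{i\ne i'}g_R(y_i-y_{i'})\ge\sum_j\mu(A_j)\underline F_R(\lambda_j).$$

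Since $\sum_j\big|\mu(A_j)-\rho_j|K_j|\big|\le\delta$, the functions $\sum_j\lambda_j1_{A_j}$ tend to $\rho$ in $L^1$ as $\delta\to0$. By Fatou's lemma along an a.e. convergent subsequence, and then by (6), the left side is at least
$$\int\underline F_R(\rho)\,d\mu\ge\int\big(e_{R/2}(\rho)+a_R\rho+b_R\big)\,d\mu.$$
Inserting this and (10) into (8) gives
$$\liminf_N N^{-1}\mathcal J(Y,\mu_N)\ge\int e_{R/2}(\rho)\,d\mu.$$
Let $R\to\infty$ and use monotone convergence. ∎

## 4. A state of exactly uniform density attaining the bound

This is the main step.

**Proposition 8.** *The infimum of $\mathrm{UEG}(1_K)/|K|$, over cubes $K\subset\mathbb R^d$ of integer volume, is at most $e_*$.*

*Proof.* Fix $0<\varepsilon<1/4$. Choose a window $\chi:\mathbb R^d\to[0,1]$, supported in $[0,1]^d$, with
$$|\{\chi=1\}|\ge1-2\varepsilon,\qquad\int\chi\le1-\varepsilon,$$
as follows.

- If $s\ge0$, let $\chi$ be the indicator of a finite disjoint union of balls, and put $q=d+1$.
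- If $s<0$, let $\chi$ be smooth, and put $q=d+2$.

In both cases $q>d-s$ and
$$|\hat\chi(\xi)|^2+|\nabla\hat\chi(\xi)|^2\le C\langle\xi\rangle^{-q}.\tag{11}$$
For balls this is the standard decay of Bessel functions. Put $\alpha=\int\chi^2\in[1-2\varepsilon,1]$.

In this proof, $C$ may depend on $s,d,\varepsilon,\chi$, but not on $J,R,X,L$ below. The constant $C_0$ depends only on $s,d$.

**Step 1: a scale with small fluctuations.** Let $R=2^J$ with $J$ a large integer. Choose a periodic $X$ of density one with $W_R(X)\le e_*+\varepsilon$, and abbreviate $W_r=W_r(X)$. Since $W_1\ge-a_1-b_1$, we have $W_R-W_1\le C$. Define
$$T(r)=r^{d-s}\int\langle rk\rangle^{-q}\,dS(k).$$
We claim that
$$\int_1^RT(r)\frac{dr}r\le C.\tag{12}$$

For $|k|\le1/2$, the inequalities $q>d-s>0$ give
$$\int_1^Rr^{d-s}\langle rk\rangle^{-q}\frac{dr}r\le C\min(R,|k|^{-1})^{d-s}\le C\int_1^R\hat\gamma_r(k)\,d\omega(r).$$
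By (5), these frequencies contribute at most $C(W_R-W_1)$ to (12).

For $|k|>1/2$, the integral on the left is at most $C|k|^{-q}$. Applying (4) to $f(x)=\gamma_1(x)e^{2\pi i\xi\cdot x}$ gives, for every $\xi$,
$$\int\hat\gamma_1(k-\xi)\,dS(k)\le1+P_X(\gamma_1)\le1+CP_X(g_2)\le C,$$
where the last step uses $W_2\le W_R$. Thus $S$ gives mass at most $C$ to every unit ball. Since $q>d$, (12) follows.

Now put
$$\eta(L)=\frac1L+\int_1^L\Big(\frac rL\Big)^{1/2}T(r)\frac{dr}r.$$
By (12), $\sum_{j=1}^J\eta(2^j)\le C$. We may therefore fix $L\in\{2,4,\dots,R\}$ with
$$\eta:=\eta(L)\le C/J\le1.$$
For $L/2\le r\le L$ we have $T(r)\ge2^{s-d}T(L)$. Hence $T(L)\le C\eta$.

Put $K=[0,L]^d$, $N=L^d$ and $\chi_L=\chi(\cdot/L)$.

**Step 2: the crystal in the window.** Let $z$ be uniform in a period cell of $X$. Define
$$\nu=\sum_{x\in X+z}\chi_L(x)\delta_x,\qquad \sigma=\nu-\chi_L,\qquad Q=\sigma(\mathbb R^d).$$
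Then $\mathbb E\nu=\chi_L$. Parseval's identity in $z$ gives, for bounded Borel $w$,
$$\mathbb E\Big|\int w\,d\sigma\Big|^2=\int|\widehat{w\chi_L}|^2\,dS.\tag{13}$$
Apply this with $w=1$ and with $w(x)=e^{-2\pi i\xi\cdot x}-1$. Use (11), the bound $T(L)\le C\eta$, and the inequality $\langle u+v\rangle^{-q}\le\langle u\rangle^{-q}\langle v\rangle^q$. We obtain
$$\mathbb EQ^2\le C\eta NL^s,\qquad \mathbb E|\hat\sigma(\xi)-\hat\sigma(0)|^2\le C\eta NL^s|L\xi|^2\langle L\xi\rangle^q.\tag{14}$$

For the scales between $1$ and $L$ we need a sharp estimate. The function $\varphi_t(\xi)=\alpha^{-1}t^d|\hat\chi(t\xi)|^2$ is an even probability density. By (13),
$$\mathbb E\,\gamma_r[\sigma]=\alpha N\int\hat\gamma_r*\varphi_L\,dS=\alpha Nr^d\int(\hat\gamma_1*\varphi_{L/r})(rk)\,dS(k).$$
For $t\ge1$ we have
$$\hat\gamma_1*\varphi_t(\xi)\le\hat\gamma_1(\xi)+Ct^{-1/2}\langle\xi\rangle^{-q}.$$
To see this, split $\int\hat\gamma_1(\xi-u)\varphi_t(u)\,du$ into two regions.

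- On $|u|\le\langle\xi\rangle/2$, use $|\hat\gamma_1(\xi-u)-\hat\gamma_1(\xi)|\le C|u|^{1/2}\langle\xi\rangle^{-q}$ and $\int|u|^{1/2}\varphi_t(u)\,du\le Ct^{-1/2}$.
- On the complement, use $\varphi_t(u)\le Ct^{d-q}\langle\xi\rangle^{-q}$ and $\int\hat\gamma_1=1$.

Write $\|\tau\|^2=(g_L-g_1)[\tau]$, which is a nonnegative quadratic form. Integrating over $1\le r\le L$ and using (5), we get
$$\mathbb E\|\sigma\|^2\le\alpha N(W_L-W_1)+C\eta N.\tag{15}$$

**Step 3: exact neutrality and exact mean density.** Let $\theta$ be the indicator of the event $\nu(\mathbb R^d)\le N$. If $\theta=0$, then $Q>\varepsilon N$, and so $\nu(\mathbb R^d)\le N+Q\le CQ^2/N$. By (14) and $L^s\le N$,
$$\mathbb P(\theta=0)\le C\eta L^s/N,\qquad \mathbb E\big[(1-\theta)\nu(\mathbb R^d)\big]\le C\eta N.\tag{16}$$
Define
$$f=1_K-\mathbb E[\theta\nu],\qquad F=\int f,\qquad\psi=f/F.$$
Then $0\le f\le1_K$ and $F\ge\varepsilon N$. The random measure
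$$m=\theta\nu+\big(N-\theta\nu(\mathbb R^d)\big)\psi$$
is positive and supported in $K$. It has mass exactly $N$, and $\mathbb Em=1_K$.

With $\tau=\theta\nu-\mathbb E[\theta\nu]$ and $Z=\tau(\mathbb R^d)$, we have
$$m-1_K=\tau-Z\psi,\qquad m=\theta\nu+(1-Z/F)f.$$
Centering minimizes a mean square. Hence every nonnegative quadratic form $B$ used below satisfies
$$\mathbb EB(\tau)\le\mathbb EB(\theta\nu-\chi_L)\le\mathbb EB(\sigma)+\mathbb P(\theta=0)B(\chi_L).$$
Moreover,
$$\Big(\int\chi_L\Big)^2\le N^2,\qquad |\hat\chi_L(\xi)-\hat\chi_L(0)|^2\le CN^2|L\xi|^2,\qquad\|\chi_L\|^2\le Na_L\le CN^2L^{-s}.$$
In view of (16), the estimates (14) and (15) therefore also hold with $(\sigma,Q)$ replaced by $(\tau,Z)$.

Since $\|\psi\|^2\le a_L/F\le CL^{-s}$, we have $\mathbb E\|Z\psi\|^2\le C\eta N$. The triangle inequality and $W_L-W_1\le C$ give
$$\mathbb E\|m-1_K\|^2\le\alpha N(W_L-W_1)+C\sqrt\eta\,N.$$

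For the scales $r\ge L$, write
$$\widehat{m-1_K}(\xi)=\hat\tau(\xi)-\hat\tau(0)+Z\big(1-\hat\psi(\xi)\big),\qquad |1-\hat\psi(\xi)|\le C|L\xi|.$$
It follows that
$$\mathbb E\,\gamma_r[m-1_K]\le C\eta NL^s\int\hat\gamma_r(\xi)|L\xi|^2\langle L\xi\rangle^q\,d\xi\le C\eta NL^s(L/r)^2.$$
Because $s>-2$, the integral of this bound against $d\omega$ over $[L,\infty)$ is at most $C\eta N$. As $m-1_K$ has total mass zero and mean zero, (1) now yields
$$\mathbb E\,h_1[m]-h_1[1_K]=\mathbb E\,h_1[m-1_K]\le\alpha N(W_L-W_1)+C\sqrt\eta\,N.\tag{17}$$

**Step 4: the short-range part.** Let $\nu_0$ be the restriction of $\theta\nu$ to $\{\chi_L=1\}$. It is a sum of unit masses at distinct points. The positive measure $m-\nu_0$ has integer mass $p=N-\nu_0(\mathbb R^d)$. By (16),
$$F\le\mathbb Ep\le(2\varepsilon+C\eta)N.\tag{18}$$

Since $g_1\ge0$,
$$\iint_{x\ne y}g_1(x-y)\,dm\,dm\le\iint_{x\ne y}g_1(x-y)\,d\nu\,d\nu+2(1-Z/F)\int g_1*f\,dm.$$
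The first term on the right has expectation at most $\alpha NP_X(g_1)$, because $\int\chi_L(x)\chi_L(x+v)\,dx\le\alpha N$ for all $v$. Using $\mathbb Em=1_K$ and $g_1*f\le a_1$, the second has expectation at most
$$2a_1F+2a_1N\,\mathbb E|Z|/F\le2a_1F+C\sqrt\eta\,N.$$
We also have $g_1[1_K]\ge a_1N-CN/L$. Finally,
$$I(m)=\iint_{x\ne y}g_1(x-y)\,dm\,dm+h_1[m]-b_1\sum_xm(\{x\})^2,$$
where $N-p\le\sum_xm(\{x\})^2\le N$. Combining these facts with (17) and (18), we obtain
$$\begin{aligned}\frac{\mathbb EI(m)-I(1_K)}N&\le\alpha P_X(g_1)-a_1-b_1+\alpha(W_L-W_1)+C_0\varepsilon+C\sqrt\eta\\&=\alpha W_L-(1-\alpha)(a_1+b_1)+C_0\varepsilon+C\sqrt\eta\\&\le e_*+C_0\varepsilon+C\sqrt\eta.\end{aligned}$$
The last line uses $W_L\le W_R\le e_*+\varepsilon$, with a larger $C_0$.

**Step 5: rounding.** If $s\ge0$, then $\chi$ is an indicator, so $m-\nu_0$ has a bounded density. In all cases we can therefore apply (7) to $\nu_0$ and $m-\nu_0$, conditionally on $z$, with $A=[0,1]^d$. This produces a random $N$-tuple of mean density $1_K$. By concavity of $\beta$,
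$$\frac{\mathrm{UEG}(1_K)}N\le e_*+C_0\varepsilon+C\sqrt\eta+\beta(\mathbb Ep/N).$$
Since $\eta\le C/J$, we can choose $J$ so large that $C\sqrt\eta\le\varepsilon$ and $\mathbb Ep/N\le3\varepsilon$. Letting $\varepsilon\to0$ finishes the proof. ∎

## 5. Proof of Theorem 1

Fix $\varepsilon>0$. By Proposition 8, there are a cube $K$ of integer volume $n_0$ and a random tuple $Y^0$ with
$$\mathbb E\nu_{Y^0}=1_K,\qquad \mathbb E\,E(Y^0)-I(1_K)\le(e_*+\varepsilon)n_0.\tag{19}$$

### 5.1 Stability of this state

**Lemma 9.** *There is $\delta_0>0$ with the following property. If $0\le f\le(1+\delta_0)1_K$, $\int f=n_0$, and $\Phi$ is a $(1+\delta_0)$-bi-Lipschitz map from $K$ into a Euclidean space, then*
$$\mathrm{UEG}(\Phi_\#f)\le(e_*+2\varepsilon)n_0.$$

*Proof.* Sample $Y^0$ and keep it with probability $\prod_i\min(1,f(y^0_i))$. The total probability $t$ of rejection satisfies
$$t\le\int_K(1-f)_+=\int_K(f-1)_+\le n_0\delta_0.$$
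The kept configurations contribute a mean density $f'\le f$ of mass $(1-t)n_0$. Upon rejection, sample $n_0$ independent points with density $(f-f')/(tn_0)$. The resulting tuple $Y$ has mean density $f$.

Since $g$ is bounded below on $K-K$,
$$\mathbb E\,E(Y)\le\mathbb E\,E(Y^0)+C_Kt+n_0\sup_{x\in K}\int|g(x-y)|(f-f')(y)\,dy.$$
The last two terms tend to zero with $\delta_0$, uniformly in $f$. Indeed, $g$ is locally integrable, $0\le f-f'\le2$, and $\int(f-f')=tn_0$. Similarly, $I(f)\to I(1_K)$ uniformly.

Finally, applying $\Phi$ changes $g(x-y)$ by at most $C\delta_0(1+|g(x-y)|)$. It therefore changes $\mathbb E\,E(Y)$ and $I(f)$ by $O(\delta_0)$. ∎

### 5.2 General densities

Apply Lemma 6 with $\delta$ small, and put $\lambda_j=(1-\sqrt\delta)\rho_j$. Pack each $K_j$ with a grid of cubes of volume $n_0/(N\lambda_j)$, leaving volume $o(1)$ as $N\to\infty$. Call their images under $\Phi_j$ *cells*.

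Let $\mu'=\min(\mu,\tilde\mu)$. Call a cell $c$ *good* if
$$\mu'(c)\ge(1-\sqrt\delta)\tilde\mu(c)=n_0/N.$$
The other cells have total $\tilde\mu$-mass at most $\sqrt\delta$.

For a good cell $c\subset A_j$, let $m_c$ be the push-forward of $n_0\mu'|_c/\mu'(c)$ under dilation by $N^{1/d}$. Then $\sum_cm_c\le\mu_N$. Moreover, $m_c$ is the dilation by $\lambda_j^{-1/d}$ of a measure $\Phi_\#f$, where $f\le(1-\sqrt\delta)^{-1}1_K$ and $\Phi$ is $(1+\delta)$-bi-Lipschitz.

Define $e^\varepsilon(\lambda)$ from $e_*+2\varepsilon$ as in (2). For $\delta$ small, Lemma 9 and scaling give
$$\mathrm{UEG}(m_c)\le n_0e^\varepsilon(\lambda_j).$$

The remainder $\mu_N-\sum_cm_c$ has a bounded density and an integer mass $p\le(C\sqrt\delta+o(1))N$. By (3) and (7),
$$\frac{\mathrm{UEG}(\mu_N)}N\le\sum_j\sum_{\text{good }c\subset A_j}|\Phi_j^{-1}(c)|\,\lambda_je^\varepsilon(\lambda_j)+\beta(p/N).$$

Let $N\to\infty$ and then $\delta\to0$. Consider the function equal to $\lambda_j$ on the good cells of $A_j$ and to zero elsewhere. It tends to $\rho$ in $L^1(M)$, is uniformly bounded, and is supported in a fixed compact set. Since $s>-d$, the function $\lambda e^\varepsilon(\lambda)$ extends continuously by zero to $\lambda=0$. The double sum therefore tends to $\int e^\varepsilon(\rho)\,d\mu$.

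Now let $\varepsilon\to0$. Together with Proposition 7 and $\mathrm{Jel}\le\mathrm{UEG}$, this proves
$$\lim_N\frac{\mathrm{Jel}(\mu_N)}N=\lim_N\frac{\mathrm{UEG}(\mu_N)}N=\int e_*(\rho)\,d\mu.\tag{20}$$

### 5.3 The periodic problem

We have $e_*\le e\le\mathrm{Per}_N(\Lambda)$. It remains to prove $\limsup_N\mathrm{Per}_N(\Lambda)\le e_*$.

Let $\Lambda_N=N^{1/d}\Lambda$, and let $D_N$ be the dilation by $N^{1/d}$ of a fixed fundamental parallelepiped of $\Lambda$. Define
$$G_N(x)=\sum_{v\in\Lambda_N}g_R(x+v)+\frac1N\sum_{k\in\Lambda_N^*\setminus\{0\}}e^{2\pi ik\cdot x}\int_R^\infty\hat\gamma_r(k)\,d\omega(r)+c_{N,R}.$$
The function $H_N=G_N-g$ extends smoothly and evenly to a neighbourhood of $0$. We choose the constant $c_{N,R}$ so that $H_N(0)=0$.

By Poisson summation, $G_N$ does not depend on $R$. Taking $R=N^{1/d}$ shows that
$$H_N(x)=N^{-s/d}H_1(N^{-1/d}x).$$
We have $|H_1(x)|\le C|x|^2$ near $0$. On any bounded set we also have $H_1(x)\ge-C|x|^2$, since $G_1$ is bounded below.

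For $X=\{x_1,\dots,x_N\}+\Lambda_N$, formula (5) and the normalization $H_N(0)=0$ give
$$NW(X)=\sum_{i\ne j}G_N(x_i-x_j)-G_N[1_{D_N}].\tag{21}$$
The infimum of the right side is unchanged if coincident points are allowed. Indeed, they have infinite energy when $s\ge0$, and $G_N$ is continuous when $s<0$.

Pack $D_N$ with translates of $K$, leaving an integer volume $p=o(N)$. Place an independent copy of $Y^0$ in each translate. Split the remainder by Lemma 5 and place one independent point with law $m_j$ for each $j$. The total mean density is $1_{D_N}$. By independence, the cross terms between different blocks cancel in the expectation of (21).

By (19), each cube contributes at most $(e_*+\varepsilon)n_0+O(N^{-(s+2)/d})$. The single points contribute
$$-\sum_jG_N[m_j]\le N\beta(p/N)+CN^{-s/d}\sum_j(\ell_j^d/N)^{2/d}.$$
Since $\sum_j\ell_j^d\le CN$ and $p\le N$, the last term is at most $CN^{-s/d}\max(1,N^{1-2/d})$. This is $o(N)$ because $s>-\min(2,d)$.

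Hence $\limsup_N\mathrm{Per}_N(\Lambda)\le e_*+\varepsilon$. Thus $e_*=e$, and (20) completes the proof of Theorem 1. ∎

## 6. Proofs of the corollaries

*Proof of Corollary 3.* Let $\tilde V=2g*\mu+V-c\ge0$. Since $\tilde V=0$ $\mu$-a.e., we have $c=2I(\mu)+\int V d\mu$. Therefore
$$E(Y)+N\sum_iV(y_i)-N^2\Big(I(\mu)+\int Vd\mu\Big)=\mathcal J(Y,N\mu)+N\sum_i\tilde V(y_i).$$
The infimum of the right side is at least $\inf_{Y\in M^N}\mathcal J(Y,N\mu)$. It is at most $\mathrm{UEG}(N\mu)$, because the last sum vanishes almost surely whenever $\mathbb E\nu_Y=N\mu$. Dilate by $N^{1/d}$ and apply Theorem 1. ∎

*Proof of Corollary 4.* By symmetry, $g*\mu$ is constant on $M$. Apply Corollary 3 with $V=0$ and $\rho=1/|M|$.

For the value of the constant we use the following case of universal optimality ([CKMRV] for $d=8,24$, and [OA, Theorem 1.1] for $d=2$): for every $r>0$ and every periodic $X$ of density one,
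$$P_X(\gamma_r)\ge P_{\Lambda_d}(\gamma_r).$$
Integrating in $r$, as in [PS2], gives $W_R(X)\ge W_R(\Lambda_d)$ for all $R$. Hence $e=W(\Lambda_d)$. ∎

## 7. Proof of Theorem 2

Let $d=1$ and $-2<s\le-1$. Put $U(x)=(\nu_Y-1_{[0,N]})((-\infty,x])$, a compactly supported function. Since $g=\int_0^\infty(\gamma_r-1)\,d\omega$, Plancherel's theorem gives a constant $c_s>0$ with
$$\mathcal J(Y,1_{[0,N]})=c_s\int|\xi|^{s+1}|\hat U(\xi)|^2\,d\xi.$$

*Upper bound for Jellium.* Take $y_j=j-\frac12$. Then $U$ is a sum of $N$ consecutive integer translates of one sawtooth $U_0$. It satisfies $\hat U_0(0)=0$ and $|\hat U_0(k)|=1/(2\pi|k|)$ for integers $k\ne0$. The function $|\xi|^{s+1}|\hat U_0(\xi)|^2$ is continuous, vanishes at $0$, and is $O(\xi^{-2})$ at infinity. Fejér's theorem, applied to its periodization, gives
$$\limsup_N\frac{\mathrm{Jel}(1_{[0,N]})}N\le c_s\sum_{k\ne0}\frac{|k|^{s+1}}{4\pi^2k^2}\le\frac{c_s}{12}.$$

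*Lower bound for the electron gas.* Let $\bar U(x)$ be the average of $U$ over the interval of length $1/\pi$ centered at $x$. Since $|\xi|^{s+1}\ge(\sin\xi/\xi)^2$, we have
$$\mathcal J(Y,1_{[0,N]})\ge c_s\int\bar U^2.$$

Suppose $\mathbb E\nu_Y=1_{[0,N]}$, and let $1\le x\le N-1$. The variable $Z=\bar U(x)+x$ is the average of the counting function of $Y$ over that interval, and $\mathbb EZ=x$. It is an integer unless the interval contains a point of $Y$. That event has probability at most $1/\pi$.

Let $k=\lfloor x\rfloor$ and $t=x-k$. The product $(Z-k)(Z-k-1)$ is nonnegative when $Z$ is an integer, and is always at least $-1/4$. Therefore
$$\mathbb E\,\bar U(x)^2=t(1-t)+\mathbb E\big[(Z-k)(Z-k-1)\big]\ge t(1-t)-\frac1{4\pi}.$$
Integrating in $x$ gives
$$\liminf_N\frac{\mathrm{UEG}(1_{[0,N]})}N\ge c_s\Big(\frac16-\frac1{4\pi}\Big)>\frac{c_s}{12},$$
because $\pi>3$. ∎
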